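\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{times}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fps}{\mathbb F_p^\times}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\ord}{ord}

\title{Patterns of power residues\\below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sign pattern of $r$ shifted Legendre symbols occurs, with frequency bounded below, in every interval of length $p^{1/2-\delta}$ modulo a large prime $p$, where $\delta=\delta(r)>0$ is explicit. Weil's bound gives this only for intervals longer than $\sqrt p$. The same conclusion holds for power residues of any fixed order at independent polynomial arguments, and the interval may be replaced by a multiplicative subgroup, or by a sum or product of boundedly many arbitrary sets of size $p^{1/2-\delta}$. In particular, a shifted subgroup of this size meets every coset of a subgroup of fixed index, and the curves $y^d=ax^h+b$ have $\gg p$ points for $h$ as large as $p^{1/2+\delta}$.

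These results follow from an inequality of Hanson--Petridis type for a sum of any fixed number of high powers. Its proof assigns one summand to each power, thickens the summands at very different scales, and lifts the resulting local relations to the generic point, where differential elimination rules them out.
\end{abstract}

\maketitle

\section{Introduction}

Addition and multiplication in a prime field are expected to behave independently. In particular, a large set built by addition, such as an interval or a sumset, should not be able to avoid a set of positive density defined by multiplicative conditions. Weil's bound~\cite{Weil} confirms this in great generality once the sets involved have more than about $\sqrt p$ elements. Going further requires an argument that distinguishes prime fields from other finite fields: in $\mathbb F_{p^2}$, the subfield $\Fp$ has square-root size, is closed under addition, and contains no nonsquare.

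In what follows, $p$ is an odd prime and $\F$ is an algebraic closure of $\Fp$. For $m\ge2$, put
\begin{equation}\label{eq:exponents}
 \gamma_m=\frac{m^2+m-2}{2},\qquad
 \theta_m=\frac{\gamma_m}{2\gamma_m+1}=\frac12-\frac1{2(m^2+m-1)}.
\end{equation}

A classical instance, studied by Davenport~\cite{Davenport}, concerns the patterns formed by consecutive Legendre symbols. By Weil's bound and completion, patterns of fixed length are equidistributed in intervals much longer than $\sqrt p\log p$. Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan~\cite{FKMRRS} removed the logarithm. For a single symbol, Burgess~\cite{Burgess} reached the length $p^{1/4+\varepsilon}$, and multiplicativity also gives information about very short patterns near the origin; see for example~\cite{Hildebrand}. These methods do not treat general patterns in general intervals. To our knowledge, already for three consecutive symbols it was not known that all patterns occur in every interval of length $p^{1/2-\delta}$, for any $\delta>0$. Our first theorem proves this for patterns of every length.

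\begin{theorem}\label{thm:legendre}
For every $r\ge1$ there are $c,C>0$ with the following property. Let $h_1,\ldots,h_r\in\Fp$ be distinct and let $s_1,\ldots,s_r\in\{1,-1\}$. Every interval $I\subseteq\Fp$ with $|I|\ge Cp^{\theta_{2^r}}$ contains at least $c|I|$ elements $x$ such that
\[
 \left(\frac{x+h_i}{p}\right)=s_i\qquad(1\le i\le r).
\]
\end{theorem}

The only property of intervals that we use is that they contain iterated sumsets. We therefore turn to sums of arbitrary sets. Here the estimates of Vinogradov and Karatsuba~\cite{Karatsuba} again need a set of size about $\sqrt p$. Using Stepanov's method~\cite{Stepanov}, Hanson and Petridis~\cite{HP} showed that $A+B\subseteq H$ implies $|A||B|\le|H|$ for every proper subgroup $H<\Fps$. The study of equality in this bound led Kalmynin~\cite{Kalmynin} to the proof of S\'ark\"ozy's conjecture~\cite{Sarkozy}, and Rudnev and Tyrrell~\cite{RT} to its extension to all proper subgroups. Cochrane, Yip and Yoo~\cite{CYY} recast these arguments as a passage from local relations to global differential identities. Cochrane~\cite{Cochrane} then went below the square root, proving that
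\begin{equation}\label{eq:cochrane}
 A+B\subseteq H\cup\{0\}\quad\Longrightarrow\quad\min\{|A|,|B|\}<10|H|^{2/5}.
\end{equation}

All of these results start from the two-term equation $T^{|H|}-1=0$, and they show that a sumset is not contained in one coset. To show that a sumset meets \emph{every} coset, or realizes every pattern, one has to handle an equation with as many terms as there are cosets or patterns. We do this at the price of using more summands.

Sums and products can be treated together. Let $(\G,*)$ be one of the groups $(\F,+)$ and $(\F^\times,\times)$. We call nonzero polynomials $f_1,\ldots,f_r$ \emph{$d$-independent on $\G$} if every product $f_1^{j_1}\cdots f_r^{j_r}$, with $0\le j_i<d$ not all zero, has a root in $\G$ whose multiplicity is not divisible by $d$. This holds, for example, when the $f_i$ are squarefree and pairwise coprime and each has a root in $\G$.

\begin{theorem}\label{thm:patterns}
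Let $d\ge2$ and $r,k\ge1$, and put $m=d^r$. There are $c,C>0$, depending only on $d,r,k$, with the following property. Let $H<\Fps$ have index $d$, and let $H_1,\ldots,H_r$ be cosets of $H$. Let $f_1,\ldots,f_r\in\Fp[T]$ be $d$-independent on $\G$, with $\deg(f_1\cdots f_r)\le k$. If $A_0,\ldots,A_m\subseteq\G\cap\Fp$ satisfy
\[
 \min_{0\le j\le m}|A_j|\ge Cp^{\theta_m},
\]
then at least $c|A_0|\cdots|A_m|$ tuples $(a_0,\ldots,a_m)\in A_0\times\cdots\times A_m$ satisfy
\[
 f_i(a_0*\cdots*a_m)\in H_i\qquad(1\le i\le r).
\]
\end{theorem}

The first few exponents are as follows.
\begin{center}
\small
\begin{tabular}{c|c|c}
prescribed values & number of terms $m$ & exponent $\theta_m$\\ \hline
one cubic character & $3$ & $5/11$\\
two Legendre symbols, or one quartic character & $4$ & $9/19$\\
three Legendre symbols & $8$ & $35/71$
\end{tabular}
\end{center}

The multiplicative case applies to shifted subgroups. Bourgain asked for nontrivial information on the values of a multiplicative character on $G+a$ when $G<\Fps$ has order about $\sqrt p$; see~\cite{Chang}. For characters of fixed order, the next corollary shows that every value is taken on a positive proportion of $G+a$, even when $|G|$ is smaller than $\sqrt p$ by a power of $p$.

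\begin{corollary}\label{cor:progressions}
There are $c,C>0$, depending only on $d,r,k$, such that the following hold.
\begin{enumerate}
\item[(i)] Let $m$, $H_i$ and $f_i$ be as in Theorem~\ref{thm:patterns}. Let $P\subseteq\G\cap\Fp$ be an arithmetic progression if $*$ is addition, and a geometric progression, for instance a coset of a subgroup, if $*$ is multiplication. If $|P|\ge Cp^{\theta_m}$, then at least $c|P|$ elements $x\in P$ satisfy $f_i(x)\in H_i$ for all $i$.
\item[(ii)] Let $d\mid p-1$, and let $f\in\Fp[T]$ have degree at most $k$ and a simple root in $\F^\times$. If $1\le h\le cp^{1-\theta_d}$, then $y^d=f(x^h)$ has at least $cp$ solutions in $(\Fps)^2$.
\end{enumerate}
\end{corollary}

For the curve in (ii), the error term in Weil's bound has order $h\sqrt p$, so that bound produces no points once $h$ is large compared with $\sqrt p$.

Our method also applies to subgroups of unbounded index, where it gives a version of~\eqref{eq:cochrane} for unions of cosets.

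\begin{theorem}\label{thm:cosets}
Let $m\ge2$ and let $H<\Fps$ have index at least $m$. Let $A_0,\ldots,A_m\subseteq\Fp$, and suppose that the nonzero elements of $A_0+\cdots+A_m$ lie in a union of $m-1$ cosets of $H$. Then
\[
 \min_{0\le j\le m}|A_j|\le C_m|H|^{\theta_m}.
\]
\end{theorem}

All the results above come from one inequality. We call nonzero polynomials $Z_1,\ldots,Z_m\in\F[T]$ \emph{$\sigma$-separated on $\G$} if, whenever $i\ne j$, there is $\alpha\in\G$ such that the integer $\ord_\alpha(Z_i/Z_j)$ is at distance at least $\sigma$ from every multiple of $p$.

\begin{theorem}\label{thm:main}
Let $m\ge2$ and $k\ge1$, and put $\gamma=\gamma_m$. There are $\varepsilon,C>0$, depending only on $m$ and $k$, with the following property. Let $n$ be an integer with $C\le n\le\sqrt p$. Let $Z_1,\ldots,Z_m\in\F[T]$ have degree at most $t$ and be $n^{1+1/\gamma}$-separated on $\G$, and assume that $Z_1\cdots Z_m$ has at most $k$ distinct roots. Let $A_0,\ldots,A_m\subseteq\G$ be finite and nonempty, with $|A_1|,\ldots,|A_m|\ge n$. If
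\begin{equation}\label{eq:vanishing}
 \sum_{i=1}^mZ_i(a_0*\cdots*a_m)=0
\end{equation}
for a proportion at least $1-\varepsilon$ of the tuples in $A_0\times\cdots\times A_m$, then
\[
 |A_0|\,n^{1+1/\gamma}\le Ct.
\]
\end{theorem}

The Hanson--Petridis inequality has the shape $|A_0|\,n\le t$, and the additional factor $n^{1/\gamma}$ is what takes us below the square root. To obtain it, we replace $a_0$ by a variable $x$ and form a matrix over $\F[x]$ from the $Z_i$ and from infinitesimal neighborhoods of $A_1,\ldots,A_m$. Equation~\eqref{eq:vanishing} gives this matrix a large kernel modulo a high power of $x-a$, for at least half of the elements $a\in A_0$. On the other hand, the matrix is injective over $\F(x)$. Counting the zeros of a maximal minor finishes the proof.

We should say what is not proved here. The expected frequency of a pattern is $d^{-r}$, and we obtain only a very small positive lower bound for it. Thus we do not prove equidistribution, or a bound of the form $o(|I|)$ for the corresponding character sums. Moreover, the number of summands grows with the number of terms, so our results do not improve~\eqref{eq:cochrane} or settle any new range of the Paley graph conjecture for two sets.

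\medskip

Section~\ref{sec:framework} contains three algebraic lemmas and defines the space of relations. Section~\ref{sec:powers} constructs the local relations, excludes relations at the generic point, and proves Theorem~\ref{thm:main}. Section~\ref{sec:applications} deduces the remaining results.

\subsection*{Notation}
For a finite set $A\subseteq\F$, let $f_A(y)=\prod_{a\in A}(y-a)$. The order of a nonzero rational function $Z$ at $\alpha$ is $\ord_\alpha Z$. Tensor products are over $\F$. We put $E=\F(x)$, and $V_E=V\otimes E$ for an $\F$-vector space $V$. The derivation $\dd$ of $E$ and the polynomial $\omega$ are defined by
\[
 \dd=\frac{d}{dx},\quad\omega(T)=1\quad\text{if $*$ is addition};\qquad
 \dd=x\frac{d}{dx},\quad\omega(T)=T\quad\text{if $*$ is multiplication}.
\]
In both cases $\omega$ has no zero in $\G$. We let $\dd$ act on $V_E$ through the factor $E$.

\section{Algebraic preliminaries}\label{sec:framework}

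We begin with polynomials on a thickened set and with two forms of Taylor's formula. We then fix the parameters for the proof of Theorem~\ref{thm:main}.

\subsection{Thickened sets}
Linearly independent polynomials in $\F[y]$ of degree less than $p$ have nonzero Wronskian. Indeed, their span has a basis with distinct degrees, and the leading coefficient of the Wronskian of this basis is a nonzero multiple of the Vandermonde determinant of the degrees. The same follows for rational functions whose numerators over a common denominator have degree less than $p$.

For a finite set $A\subseteq\F$ and $R\ge1$, consider the algebra
\[
 \F[y]/(f_A^R)=\prod_{a\in A}\F[y]/\bigl((y-a)^R\bigr).
\]
Let $b$ be the element whose component at $a$ is the constant $a$. Then $(y-b)^R=0$. Part (i) of the next lemma is a form of the Wronskian bound of Guruswami and Kopparty~\cite{GK}, and part (ii) is a dual statement.

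\begin{lemma}\label{lem:thick}
Let $|A|=n$, and let $K\ge4$ and $1\le e\le n/2$ be integers. Put $R=Ke$ and $D=nK$, and assume $nR<p$. In $\F[y]/(f_A^R)$, the following hold.
\begin{enumerate}
\item[(i)] The monomials $y^ib^j$ with $0\le i\le D/2$ and $0\le j\le e/2$ are linearly independent.
\item[(ii)] The monomials $y^ib^j$ with $0\le i\le2D$ and $0\le j<e$ span the algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A linear dependence gives a nonzero polynomial $Q(y,Y)=\sum_{j\le e/2}q_j(y)Y^j$, with $\deg q_j\le D/2$, such that $(y-a)^R\mid Q(y,a)$ for every $a\in A$. Let $W\ne0$ be the Wronskian of a basis of the span of the $q_j$. This span has dimension at most $\lfloor e/2\rfloor+1\le e$, so $\deg W\le eD/2=nR/2$. For all but at most $e/2$ elements $a\in A$, the polynomial $Q(y,a)$ is a nonzero member of the span, and then $W$ vanishes at $a$ to order at least $R-e$. Hence
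\[
 \frac{9nR}{16}\le(n-e/2)(R-e)\le\frac{nR}2,
\]
which is impossible.

(ii) Every linear functional on the algebra has the form $Q\mapsto\sum_{a\in A}\operatorname{Res}_{y=a}(\varphi_aQ)$, where $\varphi_a$ is a linear combination of $(y-a)^{-1},\ldots,(y-a)^{-R}$. Suppose that a nonzero functional kills the stated monomials. Let $s\ge1$ be the number of $a$ with $\varphi_a\ne0$, and put $r=\min\{e,s\}$. The functions
\[
 \Phi_j=\sum_{a\in A}a^j\varphi_a\qquad(0\le j<r)
\]
are linearly independent, since a nonzero polynomial of degree less than $r$ cannot have $s$ roots. Their Wronskian $W$ is nonzero because $nR<p$.

The coefficient of $y^{-i-1}$ in the expansion of $\Phi_j$ at infinity is the value of the functional on $y^ib^j$. Thus $W$ vanishes at infinity to order at least $r(2D+2)$. At a point $a$ with $\varphi_a\ne0$, the functions $\Phi_j-a^j\Phi_0$ are regular, so $W$ has a pole of order at most $R+r-1\le2R$. It has no other poles. Therefore $r(2D+2)\le2sR$. This is false if $r=e$, since $eD=nR\ge sR$, and it is false if $r=s$, since $D\ge R$.
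\end{proof}

\subsection{Taylor expansions}
On an infinitesimal neighborhood, a rational function with few zeros and poles varies like a function of small degree, however large its multiplicities are.

\begin{lemma}\label{lem:taylor}
Let $g\in\F[T]$ be squarefree of degree $k\ge1$, and let $Z\in\F(T)^\times$ have all its finite zeros and poles among the roots of $g$. For $R\ge1$ there is a polynomial $\Gamma_{Z,R}(T,T')$ of total degree at most $kR$ such that
\begin{equation}\label{eq:taylor}
 \Gamma_{Z,R}(\tau,\tau')=g(\tau)^R\frac{Z(\tau')}{Z(\tau)}
\end{equation}
whenever $\tau,\tau'$ lie in a commutative $\F$-algebra, $g(\tau)$ is a unit, and $(\tau'-\tau)^R=0$. Moreover, $\Gamma_{1,R}(T,T')=g(T)^R$.
\end{lemma}

\begin{proof}
Expand
\[
 \frac{Z(T+Y)}{Z(T)}=\prod_{g(\alpha)=0}\left(1+\frac Y{T-\alpha}\right)^{\ord_\alpha Z}=\sum_{j\ge0}w_j(T)Y^j.
\]
Each $w_j$ is homogeneous of degree $j$ in the functions $1/(T-\alpha)$, so $g^jw_j$ is a polynomial of degree at most $(k-1)j$. Take $\Gamma_{Z,R}(T,T')=g(T)^R\sum_{j<R}w_j(T)(T'-T)^j$.
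\end{proof}

The next lemma recovers half the rank of a family of vector polynomials from finitely many derivatives at one point.

\begin{lemma}\label{lem:rank}
Let $U$ be an $\F$-vector space, and extend $\dd$ to $U_E[T]$ by $\dd T=\omega(T)$. Let $S_1,\ldots,S_r\in U_E[T]$ be linearly independent over $E(T)$ and have degree at most $L$, where $2\le2L<p$. For every $\alpha\in\G$, the vectors
\[
 (\dd^lS_i)(\alpha)\qquad(1\le i\le r,\ 0\le l<2L)
\]
span a space of dimension at least $r/2$ over $E$.
\end{lemma}

\begin{proof}
We may assume that $U$ is finite-dimensional. Put $z=T-\alpha$, and let $\partial=\omega(T)^{-1}\dd$ act on $E[[z]]$ and $U_E[[z]]$, so that $\partial z=1$. Let $c_1,\ldots,c_{r'}$ be a basis of the span in question, and assume $r'\le r$. This span also contains $(\partial^lS_i)(\alpha)$ for $l<2L$. For a scalar or vector series $S$, put
\[
 \pi(S)=\sum_{l<2L}\frac{(-z)^l}{l!}\partial^lS.
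\]
The Leibniz rule and the binomial theorem give, for $f\in E[[z]]$,
\[
 \pi(fS)\equiv\pi(f)\pi(S),\qquad \pi(z)=0,\qquad S\equiv\sum_{l<2L}\frac{z^l}{l!}\pi(\partial^lS)\pmod{z^{2L}}.
\]
By the first two identities, $\pi(S)$ modulo $z^{2L}$ depends only on the constant term of $S$. By the first and third, every $S_i$ is then congruent modulo $z^{2L}$ to an $E[[z]]$-linear combination of $\pi(c_1),\ldots,\pi(c_{r'})$. It follows by multilinearity that every $r\times r$ minor of the matrix with rows $S_i$ is divisible by $z^{2L(r-r')}$. One such minor is a nonzero polynomial of degree at most $rL$. Hence $2L(r-r')\le rL$.
\end{proof}

\subsection{The grid algebra and its relations}\label{subsec:setup}
We now fix the data of Theorem~\ref{thm:main}. Define constants depending only on $m$ and $k$ by
\begin{equation}\label{eq:mu}
 \mu_1=\frac12,\qquad \mu_h=\frac{\mu_{h-1}}{500k^2}\left(\frac{\mu_{h-1}}{17}\right)^{2m}\quad(2\le h\le m),
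\end{equation}
and
\[
 \mu=\mu_m,\qquad B=\left\lceil\frac{2km}{\mu}\right\rceil,\qquad \varepsilon=\frac18\left(\frac\mu2\right)^{2m}.
\]
By averaging over subsets of size $n$, we may assume that $|A_1|=\cdots=|A_m|=n$. Choose a monic squarefree polynomial $g$ of degree $k$ that vanishes at every root of $Z_1\cdots Z_m$. Put
\[
 K=\left\lfloor\bigl(\mu B^{-m(m-1)/2}n\bigr)^{1/\gamma}\right\rfloor,\qquad D=nK,\qquad J=\left\lfloor\frac{\mu D}{4k}\right\rfloor,
\]
\[
 e_i=(BK)^{m-i},\qquad R_i=Ke_i\quad(1\le i\le m),\qquad \rho=R_1\cdots R_m.
\]
We take $n$ large enough that $K\ge4km$ and $k/n\le\varepsilon$. Since $\rho=B^{m(m-1)/2}K^{\gamma+1}$ and $\rho\ge R_1R_m=R_1K$, we have
\begin{equation}\label{eq:parameters}
 \rho\le\mu D,\qquad e_i\le R_i\le\mu n,\qquad D\le nR_i<p,\qquad D\le n^{1+1/\gamma}.
\end{equation}
In particular, the $Z_i$ are $D$-separated on $\G$. Also $J\gg_{m,k}n^{1+1/\gamma}$. Writing $R_0=J$ and using $R_{i+1}=e_i/B$ for $1\le i<m$, we obtain
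\begin{equation}\label{eq:hierarchy}
 k\sum_{j=0}^mR_j\le\frac{\mu D}2,\qquad k\sum_{j=i+1}^mR_j\le\frac{\mu e_i}2\quad(1\le i\le m).
\end{equation}

Let $\cA_i=\F[y_i]/(f_{A_i}^{R_i})$, with the element $b_i$ defined as above, and put
\[
 \cA=\cA_1\otimes\cdots\otimes\cA_m,\qquad N=\dim\cA=n^m\rho.
\]
The algebra $\cA$ is a product of local algebras of dimension $\rho$, one for each point of $A_1\times\cdots\times A_m$. Define
\[
 \cB_i=\F[y_i,b_i]\otimes\bigotimes_{j\ne i}\cA_j,
\]
where $y_i$ and $b_i$ are now independent indeterminates. We write $P\mapsto\overline P$ for the natural map $\cB_i\to\cA$. Let $\cB_i(\lambda)$ be the subspace of $\cB_i$ given by
\[
 \deg_{y_i}P\le\lambda D,\qquad \deg_{b_i}P\le\lambda e_i.
\]
No condition is imposed in the other directions. By~\eqref{eq:parameters}, Lemma~\ref{lem:thick} applies to every $\cA_i$. In particular,
\begin{equation}\label{eq:injective}
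 \cB_i(1/2)\longrightarrow\cA\quad\text{is injective}.
\end{equation}

Put
\[
 T=x*y_1*\cdots*y_m.
\]
The derivation $\dd$ kills all $y_j$ and $b_j$, and $\dd T=\omega(T)$. Every nonzero polynomial in $T$ with coefficients in $\F$ is a unit of $\cA_E$, since the image of $T$ in each residue field is transcendental over $\F$. Let
\[
 U_i=\F[b_i]\otimes\bigotimes_{j\ne i}\cA_j.
\]
As a polynomial in $y_i$ over $U_{i,E}$, the element $T$ has degree one and invertible leading coefficient. Hence $\cB_{i,E}=U_{i,E}[T]$, and the degree in $y_i$ equals the degree in $T$.

A \emph{relation} is a tuple $P=(P_1,\ldots,P_m)$, with $P_i\in\cB_{i,E}[1/g(T)]$, such that
\begin{equation}\label{eq:relation}
 \sum_{i=1}^mZ_i(T)\overline{P_i}=0\qquad\text{in }\cA_E.
\end{equation}
We say that it has \emph{size at most $\lambda$} if $P_i\in\cB_i(\lambda)_E$ for all $i$.

\section{Sums of several powers}\label{sec:powers}

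In this section we prove Theorem~\ref{thm:main}, keeping the notation of Section~\ref{subsec:setup}.

\subsection{Local relations}
Fix $a\in A_0$. Call a point $(a_1,\ldots,a_m)\in A_1\times\cdots\times A_m$, and the corresponding local factor of $\cA$, \emph{good for $a$} if $v=a*a_1*\cdots*a_m$ satisfies $g(v)\ne0$ and $\sum_iZ_i(v)=0$. When most points are good, equation~\eqref{eq:relation} has many solutions modulo $(x-a)^J$.

\begin{proposition}\label{prop:local}
Suppose that at most $4\varepsilon n^m$ points are not good for $a$. Then there are at least $4\varepsilon N$ tuples $(Q_i)\in\bigoplus_i\cB_i(\mu)[x]$ whose values at $x=a$ are linearly independent and which satisfy
\begin{equation}\label{eq:local}
 \sum_{i=1}^mZ_i(T)\overline{Q_i}\equiv0\pmod{(x-a)^J}\qquad\text{in }\cA[x].
\end{equation}
\end{proposition}

\begin{proof}
We pass from $T$ to $a*b_1*\cdots*b_m$ one variable at a time. Put $T_0=T$ and
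\[
 T_j=a*b_1*\cdots*b_{j-1}*y_j*\cdots*y_m\qquad(1\le j\le m+1).
\]
Then $x-a$ divides $T_1-T_0$, and $y_j-b_j$ divides $T_{j+1}-T_j$ for $1\le j\le m$. Thus $(T_{j+1}-T_j)^{R_j}=0$ in $\cA[x]/((x-a)^J)$ for $0\le j\le m$. Set $Z_0=1$, and define polynomials in the indeterminates $x,y_1,b_1,\ldots,y_m,b_m$ by
\begin{equation}\label{eq:product}
 P_i=\prod_{j=0}^m\Gamma_{Z_i/Z_j,\,R_j}(T_j,T_{j+1})\qquad(1\le i\le m).
\end{equation}

Each $T_j$ has degree at most one in every variable, so $\deg_{y_i}P_i\le k\sum_{j=0}^mR_j$. The variable $b_i$ does not occur in the factors with $j<i$. Nor does it occur in the factor with $j=i$, which is $\Gamma_{1,R_i}(T_i,T_{i+1})=g(T_i)^{R_i}$. Hence $\deg_{b_i}P_i\le k\sum_{j>i}R_j$. By~\eqref{eq:hierarchy}, the polynomial $P_i$ defines an element of $\cB_i(\mu/2)[x]$.

Now work in a good local factor, modulo $(x-a)^J$. All $g(T_j)$ are units there. By~\eqref{eq:taylor}, the product~\eqref{eq:product} telescopes to
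\[
 \overline{P_i}=\Psi\,\frac{Z_i(T_{m+1})}{Z_i(T)},\qquad
 \Psi=\prod_{j=0}^mg(T_j)^{R_j}\frac{Z_j(T_j)}{Z_j(T_{j+1})}.
\]
The unit $\Psi$ does not depend on $i$, and $T_{m+1}$ is the constant $v=a*a_1*\cdots*a_m$ in this factor. Therefore each $\overline{P_i}$ is a unit in this factor, and
\[
 \sum_{i=1}^mZ_i(T)\overline{P_i}=\Psi\sum_{i=1}^mZ_i(v)=0.
\]

Let $W$ be the space of polynomials over $\F$ of degree at most $\mu D/2$ in each $y_i$ and at most $\mu e_i/2$ in each $b_i$. By Lemma~\ref{lem:thick}(i), it embeds in $\cA$, and
\[
 \dim W\ge\prod_{i=1}^m\frac{\mu^2De_i}4=\left(\frac\mu2\right)^{2m}N=8\varepsilon N.
\]
The local factors that are not good have total dimension at most $4\varepsilon N$. Hence the subspace $W'\subseteq W$ of elements vanishing in all these factors has dimension at least $4\varepsilon N$. For $\varphi\in W'$, the tuple $Q_i=\varphi P_i$ lies in $\bigoplus_i\cB_i(\mu)[x]$ and satisfies~\eqref{eq:local} in every local factor. If $\varphi\ne0$, then $\varphi$ is nonzero in some good factor, where $\overline{P_1}$ is a unit, so the tuple is nonzero at $x=a$. Letting $\varphi$ run through a basis of $W'$ proves the proposition.
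\end{proof}

\subsection{Elimination at the generic point}
We next show that no relation of this size exists over $E$. This uses the separation of the $Z_i$, but not equation~\eqref{eq:vanishing}.

Relations form a module over $E[y_1,b_1,\ldots,y_m,b_m]$. They can also be differentiated in $m$ different ways. Put
\[
 \ell_{ij}=\omega\,\frac{(Z_i/Z_j)'}{Z_i/Z_j},\qquad
 (\nabla_jP)_i=\dd P_i+\ell_{ij}(T)P_i.
\]
If $P$ is a relation, then so is $\nabla_jP$: divide~\eqref{eq:relation} by $Z_j(T)$, apply $\dd$, and multiply by $Z_j(T)$. On the $j$th component, $\nabla_j$ is just $\dd$, which creates no poles and increases no degree. In general, $g\ell_{ij}$ and $\omega g'$ are polynomials of degree at most $k$. By induction, if $P_i\in\cB_{i,E}$ and $0\le l\le s$, then
\begin{equation}\label{eq:degree}
 g(T)^s(\nabla_j^lP)_i\in\cB_{i,E},\qquad
 \deg_{y_i}\bigl(g(T)^s(\nabla_j^lP)_i\bigr)\le\deg_{y_i}P_i+ks,
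\end{equation}
and the degree in $b_i$ does not increase. A zero component stays zero under all these operations.

\begin{proposition}\label{prop:generic}
The only relation of size at most $\mu$ is zero.
\end{proposition}

\begin{proof}
We prove, by induction on $h$, that no nonzero relation of size at most $\mu_h$ has at most $h$ nonzero components. For $h=1$ this follows from~\eqref{eq:injective}, since each $Z_i(T)$ is a unit.

Let $h\ge2$, put $\lambda=\mu_{h-1}$, and suppose that $P$ is a counterexample. By the induction hypothesis, it has exactly $h$ nonzero components. We shall eliminate one of them without destroying another. Put $L=\lfloor\mu_hD\rfloor$. By~\eqref{eq:parameters}, we have $\rho\le L$ and $2L<p$.

Let $I_i$ be the ideal of $\cA_E$ generated by all $\dd^l\overline{P_i}$. It is stable under $\dd$. It is already generated by the derivatives with $l\le\rho$: in each local factor, which has dimension $\rho$, the ideals generated by successive derivatives increase strictly until they become stable under $\dd$. If a relation is obtained from $P$ by the operations above, then its $i$th component maps into $I_i$.

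Choose distinct indices $u,v$ with $P_u,P_v\ne0$, labeled so that
\[
 \Delta:=\dim_EI_u\ge\dim_EI_v.
\]
By~\eqref{eq:injective}, $\Delta>0$. Choose $\alpha\in\G$ such that $\nu=\ord_\alpha(Z_u/Z_v)$ is at distance at least $D$ from $p\mathbb Z$. Then $\alpha$ is a simple root of $g$. Evaluation at $T=\alpha$ is a ring homomorphism $\cB_{u,E}\to U_{u,E}$, which we denote by $Q\mapsto Q|_\alpha$. Put
\[
 s=3L,\qquad c_l=(\dd^lP_u)|_\alpha\quad(0\le l\le s).
\]

\emph{Step 1: the values $c_l$ generate a large space.}
Let $V\subseteq U_u$ be the subspace of elements of degree less than $e_u$ in $b_u$. The elements
\begin{equation}\label{eq:generators}
 \phi\,\dd^lP_u\qquad(\phi\in V,\ 0\le l\le\rho)
\end{equation}
of $U_{u,E}[T]$ have degree at most $L$. Let $\mathcal S$ be their span over $E(T)$, and let $r$ be its dimension. The space $\mathcal S$ is stable under $\cA_j$ for $j\ne u$, and hence under $y_u$. By Lemma~\ref{lem:thick}(ii), the ideal $I_u$ is spanned over $E$ by the images of the products of~\eqref{eq:generators} with $1,y_u,\ldots,y_u^{2D}$. These products lie in $\mathcal S$ and have degree at most $2D+L<3D$. Since $\mathcal S$ projects injectively to a suitable set of $r$ coordinates, we obtain $\Delta\le3Dr$.

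Apply Lemma~\ref{lem:rank} to $r$ independent elements of the form~\eqref{eq:generators}. Since $\dd$ commutes with $V$ and $\rho+2L\le s$, this gives
\begin{equation}\label{eq:step1}
 \dim_E\sum_{l=0}^sV_E\,c_l\ge\frac r2\ge\frac\Delta{6D}.
\end{equation}

\emph{Step 2: multipliers that do not involve $y_v$.}
Put $M=\lfloor\lambda D/8\rfloor$. Let $\mathcal H$ be the space of polynomials over $E$ that do not involve $y_v$, have degree at most $2M$ in every other $y_i$, and have degree at most $\lambda e_i/8$ in every $b_i$. We claim that
\begin{equation}\label{eq:step2}
 \kappa:=\dim_E\sum_{l=0}^s(\mathcal H|_\alpha)\,c_l\ge\left(\frac\lambda{17}\right)^{2m}\frac\Delta{6D}.
\end{equation}

Let $V'\subseteq U_u$ be spanned by the monomials of degree at most $M$ in each $y_i$ with $i\ne u$, and of degree at most $\lambda e_i/8$ in each $b_i$. By Lemma~\ref{lem:thick}(ii), the space $V$ is spanned by monomials with exponents at most $2D$ in these $y_i$ and less than $e_i$ in $b_i$. Each of these $2m-1$ ranges of exponents splits into at most $17/\lambda$ blocks of the length allowed in $V'$. Thus $V$ is contained in a sum of at most $(17/\lambda)^{2m}$ monomial multiples of $V'$. By~\eqref{eq:step1}, the dimension of $\sum_lV'_E\,c_l$ is at least the right-hand side of~\eqref{eq:step2}.

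It remains to remove $y_v$. Write $T=wy_v+w'$, where $w$ and $w'$ do not involve $y_v$ and have degree at most one in each of the other variables. The element $w|_\alpha$ is a unit of $U_{u,E}$: it is $1$ in the additive case and $\alpha/y_v$ in the multiplicative case. For $0\le j\le M$,
\[
 (w^My_v^j)|_\alpha=\bigl(w^{M-j}(\alpha-w')^j\bigr)|_\alpha.
\]
Hence $(w|_\alpha)^MV'_E\subseteq\mathcal H|_\alpha$, which proves~\eqref{eq:step2}.

\emph{Step 3: many relations with independent $u$th components.}
Put $z=T-\alpha$. For $\phi\in\mathcal H$ and $0\le l\le s$, the relation $\phi\,g(T)^s\nabla_u^lP$ has $u$th component
\[
 \phi\,g(T)^s\,\dd^lP_u=g'(\alpha)^s(\phi|_\alpha)c_l\,z^s+O(z^{s+1}).
\]
By~\eqref{eq:step2}, we can choose relations $Q^{(1)},\ldots,Q^{(\kappa)}$ of this form for which these coefficients of $z^s$ are linearly independent over $E$. Put $L'=L+ks$. By~\eqref{eq:degree}, each of the chosen relations $Q$ satisfies
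\begin{equation}\label{eq:Q-degrees}
 \deg_{y_i}Q_i\le L'+2M,\qquad \deg_{b_i}Q_i\le\lambda e_i\quad(1\le i\le m),\qquad \deg_{y_v}Q_v\le L'.
\end{equation}

Put $J'=\lfloor\lambda D/(4k)\rfloor$, and consider the relations
\begin{equation}\label{eq:family}
 \nabla_v^jQ^{(q)}\qquad(0\le j\le J',\ 1\le q\le\kappa).
\end{equation}
Since $\ell_{uv}=\omega(\alpha)\nu/z+O(1)$, the operator $\nabla_v$ acts on the $u$th component by
\[
 cz^\beta+O(z^{\beta+1})\longmapsto\omega(\alpha)(\beta+\nu)\,cz^{\beta-1}+O(z^\beta)\qquad(c\in U_{u,E}).
\]
The exponents $\beta$ that occur satisfy $s-J'\le\beta\le s$, so $|\beta|<D$ and $\beta+\nu\ne0$ in $\F$. Thus, for each $j$, the $u$th components of $\nabla_v^jQ^{(1)},\ldots,\nabla_v^jQ^{(\kappa)}$ have order $s-j$ and linearly independent leading coefficients. Considering the largest $j$ in a proposed dependence shows that the $u$th components of all the relations~\eqref{eq:family} are linearly independent over $E$. Their number is
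\begin{equation}\label{eq:many}
 \kappa(J'+1)\ge\frac{\lambda}{24k}\left(\frac\lambda{17}\right)^{2m}\Delta.
\end{equation}

\emph{Step 4: the $v$th components lie in a small space.}
The $v$th component of~\eqref{eq:family} is $\dd^jQ^{(q)}_v$. By~\eqref{eq:Q-degrees}, it belongs to
\[
 X=\{S\in\cB_{v,E}:\ \deg_{y_v}S\le L',\ \deg_{b_v}S\le e_v/2,\ \overline S\in I_v\}.
\]
Let $q_0=\lfloor D/(2L'+2)\rfloor$. Since $L'+1\le5kL\le5k\mu_hD$, we have $q_0\ge1/(20k\mu_h)$. The sum of the spaces $y_v^{(L'+1)j}X$, for $0\le j<q_0$, is direct and lies in $\cB_v(1/2)_E$. By~\eqref{eq:injective}, it embeds in $I_v$. Using~\eqref{eq:mu}, we conclude that
\[
 \dim_EX\le\frac\Delta{q_0}\le20k\mu_h\Delta=\frac{\lambda}{25k}\left(\frac\lambda{17}\right)^{2m}\Delta.
\]

This is smaller than the number in~\eqref{eq:many}. Hence a nontrivial $E$-linear combination of the relations~\eqref{eq:family} has $v$th component zero. Its $u$th component is nonzero by Step~3. Multiply this combination by $g(T)^{J'}$. By~\eqref{eq:degree} and~\eqref{eq:Q-degrees}, the $i$th component of the result is a polynomial of degree at most $\lambda e_i$ in $b_i$ and at most
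\[
 L'+2M+kJ'\le4k\mu_hD+\frac{\lambda D}4+\frac{\lambda D}4\le\lambda D
\]
in $y_i$. We have found a nonzero relation of size at most $\mu_{h-1}$ with at most $h-1$ nonzero components. This contradicts the induction hypothesis.
\end{proof}

\subsection{The determinant}
The two propositions now give the inequality.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the $\F[x]$-linear map
\[
 \bigoplus_{i=1}^m\cB_i(\mu)[x]\longrightarrow\cA[x],\qquad (Q_i)\longmapsto\sum_{i=1}^mZ_i(T)\overline{Q_i}.
\]
In bases defined over $\F$, its matrix has $N$ rows, and its entries have degree at most $t$ in $x$. By Proposition~\ref{prop:generic}, the columns are linearly independent over $E$. Thus some square submatrix containing all the columns has a nonzero determinant $\delta(x)$, and $\deg\delta\le tN$.

The proportion of tuples with $g(a_0*\cdots*a_m)=0$ is at most $k/n\le\varepsilon$. Hence, on average over $a\in A_0$, at most $2\varepsilon n^m$ points are not good for $a$. Proposition~\ref{prop:local} therefore applies to at least half of the elements $a\in A_0$. For such an $a$, complete the tuples given by that proposition, using constant vectors, to the columns of a square matrix that is invertible at $x=a$. Multiplying our submatrix on the right by this matrix produces at least $4\varepsilon N$ columns divisible by $(x-a)^J$. Thus $\ord_a\delta\ge4\varepsilon NJ$, and
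\[
 \frac{|A_0|}2\cdot4\varepsilon NJ\le tN.
\]
Since $J\gg_{m,k}n^{1+1/\gamma}$, the theorem follows.
\end{proof}

\begin{remark}
The separation hypothesis cannot be dropped, as the equation $T^{p-1}-1=0$ on $\Fps$ shows. It is also the reason why the applications are specific to prime fields. For a character of fixed order of $\mathbb F_q$, the polynomials $Z_i$ have degree comparable to $q$, while no separation can exceed $p/2$. Our applications need separation a little larger than the square root of the degree, which is possible only when $q=p$.
\end{remark}

\subsection{Comparison with previous approaches}
Hanson and Petridis~\cite{HP} construct one polynomial of degree $|H|$ with a zero of order $|B|$ at each point of $A$. When these zeros exhaust the degree, further Taylor coefficients give the differential identities of~\cite{CYY}. Below the square root the zeros account for only a small part of the degree, and a higher multiplicity is needed. Here the auxiliary polynomial is a determinant, as in Laurent's method of interpolation determinants~\cite{Laurent}, and its multiplicity per row has order $n^{1+1/\gamma}$.

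The closest earlier work is that of Cochrane~\cite{Cochrane}, and we take three ideas from it. The first is to expand the value of a power at a point of the sumset about a nearby variable point, as in~\eqref{eq:product}. A reversed Taylor expansion of this kind also drives the list-decoding algorithm of~\cite{BCPZZ}. The second is to differentiate a relation repeatedly and to read off independence from orders at a pole, as in Step~3. The third is the use of the Wronskian bound of~\cite{GK}.

The argument of~\cite{Cochrane} relies on the fact that one of its two terms is constant, so that only the other has to be expanded. With three or more terms, no normalization leaves only one nonconstant term. The product~\eqref{eq:product} instead uses a different normalization in each direction: in direction $i$ we divide by $Z_i$. The other directions then disturb the coefficient $P_i$ only mildly, provided that $R_1,\ldots,R_m$ decrease rapidly, a device familiar from Roth's lemma~\cite{Roth}. The cost is that each coefficient is controlled in one direction only, and Proposition~\ref{prop:generic} is the nonvanishing statement that this requires.

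\section{Power residues}\label{sec:applications}

\subsection{Sumsets and product sets}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}]
Let $\varepsilon$ and $C_0$ be the constants of Theorem~\ref{thm:main} for $m$ and $k$, and write $\gamma=\gamma_m$. Choose $C_1$ with $C_1^{2+1/\gamma}>C_0k$, and put $n=\lceil C_1p^{\theta_m}\rceil$. By~\eqref{eq:exponents},
\begin{equation}\label{eq:n-large}
 n^{2+1/\gamma}>C_0kp.
\end{equation}
We take $C\ge C_1$, so that $|A_j|\ge n$ for all $j$. By increasing $C$ we may assume that $p$ is large, since the hypothesis is vacuous when $Cp^{\theta_m}>p$. Thus
\[
 C_0\le n\le\sqrt p,\qquad n^{1+1/\gamma}\le p/d-k,\qquad k/n\le\varepsilon/2.
\]

The coset $H_i$ is the solution set of $v^{(p-1)/d}=\zeta_i$ for some $d$th root of unity $\zeta_i\in\Fp$. For $\mathbf j\in\{0,\ldots,d-1\}^r$, put
\[
 Z_{\mathbf j}=\prod_{i=1}^r\bigl(\zeta_i^{-1}f_i^{(p-1)/d}\bigr)^{j_i}.
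\]
These $m$ polynomials have degree at most $kp$, and their product has at most $k$ distinct roots. If $\mathbf j\ne\mathbf j'$, then $d$-independence gives $\alpha\in\G$ such that
\[
 w=\sum_{i=1}^r(j_i-j_i')\ord_\alpha f_i
\]
is not divisible by $d$. Since $|w|\le dk$, the integer $\ord_\alpha(Z_{\mathbf j}/Z_{\mathbf j'})=wp/d-w/d$ is at distance at least $p/d-k$ from $p\mathbb Z$. Hence the $Z_{\mathbf j}$ are $n^{1+1/\gamma}$-separated on $\G$.

By~\eqref{eq:n-large}, the conclusion of Theorem~\ref{thm:main} fails with $t=kp$. Therefore the sum
\[
 \sum_{\mathbf j}Z_{\mathbf j}(v)=\prod_{i=1}^r\sum_{j=0}^{d-1}\bigl(\zeta_i^{-1}f_i(v)^{(p-1)/d}\bigr)^j,\qquad v=a_0*\cdots*a_m,
\]
is nonzero for a proportion greater than $\varepsilon$ of the tuples. The tuples for which some $f_i(v)$ vanishes form a proportion at most $k/n\le\varepsilon/2$. For any other tuple, the sum is nonzero exactly when $f_i(v)\in H_i$ for all $i$. The theorem follows with $c=\varepsilon/2$.
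\end{proof}

\subsection{Intervals and shifted subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:progressions}]
(i) Write $P=\{u*w^{*j}:0\le j<|P|\}$, where $w^{*j}$ is the $j$th power of $w$ in $\G$. Put $n=\lfloor|P|/(m+1)\rfloor$ and
\[
 A_1=\cdots=A_m=\{w^{*j}:0\le j<n\},\qquad A_0=u*A_1.
\]
Then $A_0*\cdots*A_m\subseteq P$. If $C$ is large enough, Theorem~\ref{thm:patterns} gives $\gg n^{m+1}$ tuples with the required pattern. An element of $P$ arises from at most $n^m$ tuples, so $\gg n\gg|P|$ elements of $P$ have this pattern.

(ii) Let $G=\{x^h:x\in\Fps\}$, so that $|G|\ge(p-1)/h$. The polynomial $f$ is $d$-independent on $\F^\times$. If $c$ is small enough, part (i) applies to $P=G$ with $r=1$, and shows that $f(v)$ is a nonzero $d$th power for $\gg|G|$ elements $v\in G$. Each of them equals $x^h$ for $(p-1)/|G|$ values of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:legendre}]
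The polynomials $T+h_1,\ldots,T+h_r$ are $2$-independent on $(\F,+)$. Apply Corollary~\ref{cor:progressions}(i) with $d=2$, $k=r$ and $P=I$.
\end{proof}

\subsection{Unions of cosets}

\begin{proof}[Proof of Theorem~\ref{thm:cosets}]
We may assume that all the sets are nonempty. Put $q=|H|$. Every $A_j$ has at most $mq$ elements, so we may also assume that $q$ is large in terms of $m$. If the cosets are $\xi_1H,\ldots,\xi_{m-1}H$, then the polynomial
\[
 \prod_{j=1}^{m-1}(T^q-\xi_j^q)
\]
vanishes at every nonzero element of the sumset. Let $Z_1,\ldots,Z_{m'}$ be its nonzero terms, so that $2\le m'\le m$. The orders at $0$ of two of these terms differ by $jq$ with $1\le j\le m-1$. Since $H$ has index at least $m$, we have $q\le jq\le p-1-q$. Thus the terms are $q$-separated on $(\F,+)$.

Fix one element in each of $A_{m'+1},\ldots,A_m$, and translate $A_0$ by their sum. Let $\varepsilon$ and $C_0$ be the constants of Theorem~\ref{thm:main} for $m'$ terms and $k=1$, and write $\gamma=\gamma_{m'}$. Choose $C_1$ with $C_1^{2+1/\gamma}>C_0m$, and put $n=\lceil C_1q^{\theta_{m'}}\rceil$. As $q$ is large,
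\[
 C_0\le n\le\sqrt p,\qquad n^{1+1/\gamma}\le q,\qquad 1/n\le\varepsilon.
\]
Suppose that every $A_j$ has at least $n$ elements. Then $a_0+\cdots+a_{m'}=0$ for a proportion at most $1/n$ of the tuples, so Theorem~\ref{thm:main} applies with $t=mq$. It gives $n^{2+1/\gamma}\le C_0mq$, contrary to the choice of $C_1$. Hence $\min_j|A_j|<n$, and the theorem follows because $\theta_{m'}\le\theta_m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCPZZ}
J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng.
Algorithmic list decoding of Reed--Solomon codes up to capacity.
arXiv:2609.08005, 2026.

\bibitem{Burgess}
D.~A. Burgess.
On character sums and primitive roots.
\emph{Proc. London Math. Soc. (3)}, 12:179--192, 1962.

\bibitem{Chang}
M.-C. Chang.
Character sums in finite fields.
In \emph{Finite fields: theory and applications}, Contemp. Math. 518, pages 83--98. Amer. Math. Soc., 2010.

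\bibitem{Cochrane}
A.~Cochrane.
Breaking the square-root barrier for Paley cliques and bilinear character sums.
arXiv:2612.36673, 2026.

\bibitem{CYY}
A.~Cochrane, C.~H. Yip, and S.~Yoo.
Additive decompositions of multiplicative subgroups via differential identities.
arXiv:2608.02568, 2026.

\bibitem{Davenport}
H.~Davenport.
On the distribution of quadratic residues (mod $p$).
\emph{J. London Math. Soc.}, 6:49--54, 1931.

\bibitem{FKMRRS}
\'E.~Fouvry, E.~Kowalski, P.~Michel, C.~S. Raju, J.~Rivat, and K.~Soundararajan.
On short sums of trace functions.
\emph{Ann. Inst. Fourier (Grenoble)}, 67:423--449, 2017.

\bibitem{GK}
V.~Guruswami and S.~Kopparty.
Explicit subspace designs.
\emph{Combinatorica}, 36:161--185, 2016.

\bibitem{HP}
B.~Hanson and G.~Petridis.
Refined estimates concerning sumsets contained in the roots of unity.
\emph{Proc. London Math. Soc. (3)}, 122:353--358, 2021.

\bibitem{Hildebrand}
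A.~Hildebrand.
On the least pair of consecutive quadratic nonresidues.
\emph{Michigan Math. J.}, 34:57--62, 1987.

\bibitem{Kalmynin}
A.~Kalmynin.
On additive irreducibility of multiplicative subgroups.
arXiv:2504.10202, 2025.

\bibitem{Karatsuba}
A.~A. Karatsuba.
The distribution of values of Dirichlet characters on additive sequences.
\emph{Soviet Math. Dokl.}, 44:145--148, 1992.

\bibitem{Laurent}
M.~Laurent.
Linear forms in two logarithms and interpolation determinants.
\emph{Acta Arith.}, 66:181--199, 1994.

\bibitem{Roth}
K.~F. Roth.
Rational approximations to algebraic numbers.
\emph{Mathematika}, 2:1--20, 1955.

\bibitem{RT}
M.~Rudnev and F.~Tyrrell.
Multiplicative subgroups of prime fields are not sumsets.
arXiv:2607.24270, 2026.

\bibitem{Sarkozy}
A.~S\'ark\"ozy.
On additive decompositions of the set of quadratic residues modulo $p$.
\emph{Acta Arith.}, 155:41--51, 2012.

\bibitem{Stepanov}
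S.~A. Stepanov.
On the number of points of a hyperelliptic curve over a finite prime field.
\emph{Math. USSR-Izv.}, 3:1103--1114, 1969.

\bibitem{Weil}
A.~Weil.
On some exponential sums.
\emph{Proc. Nat. Acad. Sci. U.S.A.}, 34:204--207, 1948.

\end{thebibliography}

\end{document}
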